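\documentclass[11pt,reqno]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\CHb}{\mathrm{CH}^{\bullet}}
\newcommand{\PP}{\mathrm{PP}}
\newcommand{\QSym}{\mathrm{QSym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
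\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Wb}{\overline{\mathcal{W}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\title[Graded points and Chow rings]{Graded points and the Chow ring of a smooth algebraic stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral Chow ring of a smooth algebraic stack of finite type, with separated diagonal and affine stabilizers, is generated in bounded degree. The geometric points of its spectrum are the connected components of the stacks of graded points. For stacks with quasi-affine inertia in characteristic zero, we also identify the strictly henselian local rings of the spectrum. No presentation as a quotient is assumed. As an application, we answer two questions of Bae and Schmitt about stacks of prestable curves.
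\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kresch constructed an integral intersection theory for Artin stacks with affine stabilizers (\cite{Kresch}). It applies to stacks that are not global quotients, and such stacks already occur as open substacks of the stack $\fM_{g,n}$ of prestable curves (\cite[Prop.~5.2]{KreschFlat}).

Chow rings of this kind have been computed case by case. Fulghesu treated rational curves with at most three nodes (\cite{Fulghesu}). Oesinghaus proved that the Chow ring of J.~Li's stack $\cT$ of expanded pairs is the ring $\QSym$ of quasisymmetric functions, and that the open substack $\cT^{\le d}$ of expansions of length at most $d$ gives the ring $\QSym_d$ in $d$ variables (\cite{Oesinghaus}). He obtains these rings as inverse limits of polynomial rings, one for each stabilizer torus. The rational Chow rings of Artin fans have a similar description (\cite{MPS}). Bae and Schmitt found additive generators and relations for the rational Chow groups of $\fM_{0,n}$. They asked whether an open union of strata in $\fM_{0,n}$ has a finitely generated rational Chow ring when it is of finite type, and whether it always has a rational Hilbert series (\cite[Questions 1 and 2]{BS2}).

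For a quotient stack, questions like these can be approached through the Chern classes of a vector bundle on which all stabilizers act faithfully. This is how Venkov proved that the cohomology of a classifying space is finitely generated (\cite{Venkov}), and how Totaro proved that its Chow ring is generated in bounded degree (\cite{Totaro}). Quillen described the spectrum of an equivariant cohomology ring modulo $p$ (\cite{Quillen}). His theorem has analogues for Chow rings of quotient stacks modulo $p$, due to Yagita, Totaro and Hemminger (\cite{Yagita,Totaro,Hemminger}), and for the \'etale cohomology of quotient stacks and of certain Deligne--Mumford stacks, due to Illusie and Zheng (\cite{IZ}). Recently, Nath proved that $H^\bullet(\cX,\bQ_\ell)$ is finitely generated when $\cX$ is smooth of finite type with quasi-affine diagonal (\cite{Nath}). That hypothesis fails already for $\cT^{\le2}$ (Remark~\ref{rem.diagonal}).

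We show that a description like that of Oesinghaus holds for every smooth stack $\cX$ of finite type with separated diagonal and affine stabilizers. Let $\PP(\cX)$ be the inverse limit of the rings $\CHb(BD)$, taken over diagonalizable groups $D$ and deformation classes of morphisms $BD\to\cX$. In Theorem~\ref{thm.main} we prove that $\CHb(\cX)$ is generated in bounded degree, and that
\[
\CHb(\cX)\longrightarrow\PP(\cX)
\]
is finite, has nilpotent kernel and induces a universal homeomorphism of spectra. More precisely, for an algebraically closed field $K$ of any characteristic, we obtain a bijection
\[
\{K\text{-graded points of }\cX\}/\text{deformation}\ \xrightarrow{\ \sim\ }\ \Hom(\CHb(\cX),K).
\]
Theorem~\ref{thm.local} recovers the nilpotent structure. It states that, \'etale locally at a graded point, the Chow ring of $\cX$ agrees with that of the stack of deformations of this graded point. For this theorem we need characteristic zero and a quasi-projectivity hypothesis, which holds when the inertia is quasi-affine. Over $\bC$, the method also shows that $H^\bullet(\cX,\bZ)$ is a finitely generated ring (Theorem~\ref{thm.cohomology}).

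We replace Chern classes by fundamental classes. The deformations of a graded point sweep out a closed substack, and the class of this substack is nonzero at the graded point (Lemma~\ref{lem.key}). This class is defined on all of $\cX$, so nothing has to be glued across strata. The underlying observation, that the normal bundle of a fixed locus has no zero weights, comes from the localization theorem (\cite{EGloc}; see \cite{AKLPR} for a version on stacks that uses line bundles).

In Section~\ref{sn.curves} we prove that every open substack of $\fM_{g,n}$ of finite type, for $(g,n)\ne(1,0)$, has a finitely generated tautological ring. In genus $0$ this answers the first question of Bae and Schmitt, and in characteristic zero we obtain the same answer with integer coefficients. Their second question has a negative answer.

\subsubsection*{Notation}
We work over an algebraically closed field $k$, of any characteristic unless stated otherwise. The word \emph{stack}, used without qualification, means an algebraic stack of finite type over $k$ with quasi-compact and separated diagonal and with affine stabilizers. The stabilizer of $x\in\cX(k)$ is $G_x$. The character group of a diagonalizable group scheme $D$ is $\widehat D$, and $D_\Lambda$ is the diagonalizable group with character group $\Lambda$. The letter $K$ denotes an algebraically closed field, unrelated to $k$. Chow groups have integer coefficients unless a subscript says otherwise.

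\section{Graded points}

Stacks of morphisms from the classifying stack of a torus, and their connected components, are studied in \cite{HL,BHIK}, from which we take the term \emph{graded point}. We allow all diagonalizable groups, because the finite ones account for torsion in the Chow ring.

\subsection{Definitions}
Let $\cX$ be a stack and $D$ a diagonalizable group. A morphism $S\times BD\to\cX$ is a pair $(x,\rho)$ of an object $x\in\cX(S)$ and a homomorphism $\rho\colon D_S\to\Aut(x)$. For $S=\Spec k$, it is representable if and only if $\rho$ is injective. We write $\cX^D=\underline{\Hom}(BD,\cX)$. Forgetting $\rho$ gives a morphism $\cX^D\to\cX$.

\begin{proposition}\label{prop.hom}
Let $\cX$ be a smooth stack.
\begin{enumerate}[(i)]
\item $\cX^D$ is a smooth algebraic stack, locally of finite type. At a $k$-point $(x,\rho)$, its tangent space maps onto the invariant subspace $(T_x\cX)^D$.
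\item The subgroup $\ker\rho\subset D$ is the same for all $k$-points of a connected component of $\cX^D$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Thm.~5.10]{AHR}, a Hom stack over $k$ is algebraic and locally of finite type if the source is of finite type, with affine diagonal and a proper good moduli space, and the target is quasi-separated and locally of finite type with affine stabilizers. This applies here. The tangent complex of $\cX$ is perfect in degrees $-1$ and $0$, and $BD$ has no higher quasi-coherent cohomology. Hence the obstruction space of a morphism $BD\to\cX$ is zero, and its space of first-order deformations is $(T_x\cX)^D$. This proves (i).

It follows that each connected component of $\cX^D$ is irreducible. Any two of its $k$-points are therefore joined by a chain of families $(x,\rho)$ over connected smooth affine varieties $S$. Consider one such family, let $s\in S(k)$, and let $D'=\ker\rho_s$. If $\rho|_{D'}$ is trivial on one infinitesimal neighborhood of $s$, then on the next one it is given by a homomorphism from $D'$ to a vector group, so it is trivial there too. The kernel of $\rho|_{D'}$ is a closed subscheme of $D'\times S$, because the diagonal of $\cX$ is separated. Its ideal lies in $\bigcap_n\mathfrak m_s^n\,\cO(S)[\widehat{D'}]=0$. Thus $\ker\rho_s\subset\ker\rho_{s'}$ for all $s'\in S(k)$, and (ii) follows by symmetry.
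\end{proof}

\begin{definition}
A \emph{$K$-graded point} of a stack $\cX$ is a triple $\gamma=(\Lambda,x,\rho)$, where $\Lambda\subset K$ is a finitely generated additive subgroup, $x\in\cX(k)$, and $\rho\colon D_\Lambda\to G_x$ is injective. It is \emph{trivial} if $\Lambda=0$.

Suppose that $\cX$ is smooth. We let $\cW_\gamma$ be the connected component of $\cX^{D_\Lambda}$ that contains $(x,\rho)$. By Proposition~\ref{prop.hom}, all its $k$-points are $K$-graded points, and we call them \emph{equivalent} to $\gamma$. The set of equivalence classes is denoted by $\Gamma_K(\cX)$.
\end{definition}

The group $D_\Lambda$ is a torus if $K$ has characteristic $0$, and a power of $\mu_p$ if $K$ has characteristic $p$. Representable morphisms send graded points to graded points. Given a representable morphism $f\colon BD\to\cX$ and an additive map $\xi\colon\widehat D\to K$, we obtain a graded point $(f,\xi)$ by putting $\Lambda=\xi(\widehat D)$ and restricting $f$ to $D_\Lambda\subset D$. It is trivial if and only if $\xi=0$. We also write $\xi$ for the induced ring homomorphism $\Sym\widehat D\to K$, where the symmetric algebra is taken over $\bZ$.

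\subsection{Piecewise polynomials as a limit}

\begin{definition}
A \emph{piecewise polynomial} of degree $d$ on a smooth stack $\cX$ assigns an element of $\Sym^d\widehat D$ to each morphism $BD\to\cX$ with $D$ diagonalizable. The assignment must be constant on the connected components of $\cX^D$ and compatible with homomorphisms $D'\to D$. We denote the resulting graded ring by $\PP(\cX)$.
\end{definition}

A piecewise polynomial has a value at each $K$-graded point, obtained by applying the map $\Sym\Lambda\to K$. This value depends only on the equivalence class.

\begin{example}
The elements of $\Gamma_K(B\GL_n)$ are the unordered $n$-tuples in $K$, and $\PP(B\GL_n)$ is the ring of symmetric polynomials in $n$ variables.
\end{example}

\begin{example}\label{ex.T}
The stack $\cT^{\le d}$ has one point for each $\ell\le d$. It is a chain with $\ell$ nodes and has stabilizer $\bG_m^\ell$. A morphism $BD\to\cT^{\le d}$ is thus a sequence of at most $d$ characters. A node can be smoothed equivariantly exactly when its character is zero. Hence $\Gamma_K(\cT^{\le d})$ is the set of words of length at most $d$ in the alphabet $K\setminus\{0\}$. A piecewise polynomial is a polynomial in $d$ variables that is unchanged when a zero argument is moved to another position. In other words, $\PP(\cT^{\le d})=\QSym_d$.
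\end{example}

\section{Definitions and setup}

\subsection{Chow groups}
We use the following facts from \cite[Thm.~2.1.12 and \S\S4--5]{Kresch}. The groups $\CH_j(\cY)$ of a stack vanish for $j>\dim\cY$. They have flat pullback, projective pushforward and a right exact excision sequence. They satisfy homotopy invariance and the projective bundle formula, and for quotient stacks they agree with the groups of \cite{EG}.

Representable morphisms between smooth stacks have refined Gysin maps. These are functorial, and they commute with each other, with flat pullback and with projective pushforward. For a closed immersion $i$ of smooth stacks with normal bundle $N$, we have $i^*i_*b=\ctop(N)\,b$. If $\cX$ is smooth, the Gysin map of the diagonal makes $\CHb(\cX)$ a commutative ring, graded by codimension and contravariant in $\cX$. It also makes $\CH_\bullet(\cY)$ a $\CHb(\cX)$-module for every stack $\cY$ over $\cX$, and all the maps just listed are linear for these module structures.

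For a smooth variety $S$ we have
\begin{equation}\label{eq.kunneth}
\CHb(S\times BD)=\CHb(S)\otimes\Sym\widehat D .
\end{equation}
Indeed, a factor $B\bG_m$ adjoins a variable to the Chow ring, by the projective bundle formula, and $B\mu_m$ is the complement of the zero section in the $m$-th power of the universal line bundle on $B\bG_m$. If $S$ is connected, then by \eqref{eq.kunneth} the restriction to $\{s\}\times BD$ does not depend on $s\in S(k)$. For a smooth stack $\cX$, pullback therefore defines a homomorphism $\CHb(\cX)\to\PP(\cX)$. In particular, each $\gamma\in\Gamma_K(\cX)$ has an \emph{evaluation}
\[
\ev_\gamma\colon\CHb(\cX)\longrightarrow K .
\]

\subsection{Models}
We reduce a stack $\cY$ to stacks of the form $S\times BD$ in three steps.

\begin{enumerate}[(1)]
\item By \cite[Prop.~2.6]{HR}, $\cY$ has a finite filtration by closed substacks whose strata have the form $[V/\GL_n]$ with $V$ quasi-affine. We give the strata their reduced structure and refine the filtration until they are smooth.
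\item We replace each stratum $[V/\GL_n]$ by $[V/T]$, where $T$ is the diagonal torus. This is an iterated affine bundle over a flag bundle. Its Chow ring is a finite free graded module over that of $[V/\GL_n]$, and is generated over it by the characters of $T$.
\item Each $[V/T]$ has a finite filtration by closed substacks with strata $S\times BD$, where $S$ is a connected smooth affine variety and $D\subset T$. This is the generic slice theorem of \cite{Thomason}. Indeed, a reduced $T$-stable closed subscheme of $V$ contains a smooth, irreducible, $T$-stable affine open subset. Its coordinate ring is graded by $\widehat T$. After we invert finitely many homogeneous generators, it becomes a Laurent polynomial ring over its part of degree zero, so its spectrum is $S\times T/D$.
\end{enumerate}

The result is a finite collection of representable morphisms $S_i\times BD_i\to\cY$, which we call a set of \emph{models} of $\cY$. We choose points $s_i\in S_i(k)$, let $f_i\colon BD_i\to\cY$ be the corresponding restrictions, and put $P_i=\Sym\widehat{D_i}$.

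Every representation of a diagonalizable group is a sum of characters. Consequently, \emph{every morphism $BD\to\cY$ factors through a model}, by means of a point of $S_i$ and a homomorphism $D\to D_i$. If $\cY$ is smooth, every graded point is thus equivalent to some $(f_i,\xi)$.

We call a graded group \emph{bounded} if it is nonzero in only finitely many degrees.

\begin{lemma}\label{lem.models}
Let $\cY\to\cX$ be a morphism of stacks with $\cX$ smooth, and choose models of $\cY$.
\begin{enumerate}[(i)]
\item Let $R\to\CHb(\cX)$ and $R\to C$ be homomorphisms of commutative rings. If $P_i\otimes_RC=0$ for all $i$, then $\CH_\bullet(\cY)\otimes_RC=0$.
\item Let $I\subset\CHb(\cX)$ be a homogeneous ideal. If all $P_i/IP_i$ are bounded, then so is $\CH_\bullet(\cY)/I\,\CH_\bullet(\cY)$.
\item Some power of the kernel of $\CHb(\cX)\to\prod_iP_i$ annihilates $\CH_\bullet(\cY)$.
\end{enumerate}
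The same statements hold with rational coefficients.
\end{lemma}

\begin{proof}
Each of the three conclusions is a property of a graded $\CHb(\cX)$-module that passes to quotients and to extensions. By \eqref{eq.kunneth}, the module $\CHb(S_i\times BD_i)$ has a finite filtration with quotients $\CH^j(S_i)\otimes P_i$, on which $\CHb(\cX)$ acts through $P_i$. These quotients have the property in question. By excision, so do the Chow groups of the stacks $[V/T]$. Those of $[V/\GL_n]$ are direct summands of these. A second use of excision gives the result for $\cY$.
\end{proof}

\section{Cycle group calculations}

\subsection{The Chow ring and its spectrum}

\begin{theorem}\label{thm.main}
Let $\cX$ be a smooth algebraic stack of finite type over $k$, with quasi-compact and separated diagonal and with affine stabilizers.
\begin{enumerate}[(i)]
\item For every algebraically closed field $K$, evaluation is a bijection from $\Gamma_K(\cX)$ to the set of ring homomorphisms $\CHb(\cX)\to K$.
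\item There are homogeneous classes $a_1,\dots,a_r$ of positive degree and an integer $N$ such that $\CHb(\cX)$ is generated as a $\bZ[a_1,\dots,a_r]$-module by elements of degree at most $N$.
\item The ring $\PP(\cX)$ is finitely generated. The homomorphism $\CHb(\cX)\to\PP(\cX)$ is finite, has nilpotent kernel and induces a universal homeomorphism of spectra.
\end{enumerate}
\end{theorem}

\begin{remark}
By (ii), the ring $\CHb(\cX)$ is finitely generated if and only if each group $\CH^d(\cX)$ is finitely generated. The latter condition already fails for a complex elliptic curve. For $\cX=\cT^{\le d}$, the homomorphism in (iii) is an isomorphism, by \cite{Oesinghaus} and Example~\ref{ex.T}.
\end{remark}

For a graded point $\gamma$, let $\cZ_\gamma\subset\cX$ be the closure of the image of $\cW_\gamma$, with its reduced structure. It is integral, because $\cW_\gamma$ is irreducible.

\begin{lemma}\label{lem.key}
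Let $\cZ^\circ\subset\cZ_\gamma$ be a nonempty smooth open substack, with normal bundle $N$ in $\cX$. Then $\gamma$ is equivalent to a graded point $(\Lambda,x,\rho)$ of $\cZ^\circ$, and all weights of $D_\Lambda$ on $N_x$ are nonzero. In particular,
\[
\ev_\gamma([\cZ_\gamma])\neq0 .
\]
\end{lemma}

\begin{proof}
The preimage of $\cZ^\circ$ in $\cW_\gamma$ is open and nonempty, so it has a $k$-point $(x,\rho)$. Put $D=D_\Lambda$. Since $\cW_\gamma$ is reduced, the morphism $\cW_\gamma\to\cX$ factors through $\cZ_\gamma$. By Proposition~\ref{prop.hom}(i), the space $(T_x\cX)^D$ then lies in the image of the first map of the exact sequence of $D$-modules
\[
T_x\cZ^\circ\longrightarrow T_x\cX\longrightarrow N_x\longrightarrow0 .
\]
Taking invariants is exact, so $N_x^D=0$. The class $[\cZ_\gamma]$ restricts to $\ctop(N)$ on $\cZ^\circ$. Its value is the product of the weights of $N_x$, which are nonzero elements of the field $K$.
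\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}(i)]
Put $A=\CHb(\cX)$ and choose models of $\cX$. Let $\phi\colon A\to K$ be a homomorphism. Since $A\otimes_AK\ne0$, Lemma~\ref{lem.models}(i) shows that $P_i\otimes_AK\neq0$ for some $i$. This is a finitely generated $K$-algebra, so $\phi$ extends to a homomorphism $\xi\colon P_i\to K$. The graded point $(f_i,\xi)$ has evaluation $\phi$. This proves surjectivity.

Now let $\gamma$ and $\gamma'$ have the same evaluation. By Lemma~\ref{lem.key}, the class $[\cZ_\gamma]$ has a nonzero value at every $k$-point of $\cW_{\gamma'}$. This class restricts to zero on $\cX\setminus\cZ_\gamma$, so $\cZ_{\gamma'}\subset\cZ_\gamma$. By symmetry the two substacks are equal. We call this substack $\cZ$ and its inclusion $\iota$.

Choose a nonempty smooth open substack $\cZ^\circ=[V/\GL_n]$ of $\cZ$ with $V$ quasi-affine. We may assume that $\gamma=(\Lambda,x,\rho)$ and $\gamma'=(\Lambda',x',\rho')$ both lie in $\cZ^\circ$. Let $\psi,\psi'\colon\CHb(\cZ^\circ)\to K$ be their evaluations there, and put $e=\ctop(N)$. Any class $b$ on $\cZ^\circ$ extends to a class $\bar b\in\CH_\bullet(\cZ)$, and $\iota_*\bar b\in A$ restricts to $eb$ on $\cZ^\circ$. Therefore
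\[
\psi(e)\,\psi(b)=\psi'(e)\,\psi'(b).
\]
By the lemma, $\psi(e)=\psi'(e)\ne0$. We conclude that $\psi=\psi'$.

Let $E$ be the vector bundle of rank $n$ on $[V/\GL_n]$, and let $\lambda_1,\dots,\lambda_n\in\Lambda$ be the weights of $\rho$ on $E_x$. They generate $\Lambda$, because $\rho$ is injective and $G_x$ acts faithfully on $E_x$. The identity
\[
\prod_j(t+\lambda_j)=\sum_j\psi(c_j(E))\,t^{n-j}
\]
in $K[t]$ shows that $\gamma'$ has the same weights. In particular $\Lambda=\Lambda'$, and the weights define an embedding of $D=D_\Lambda$ in $T$. Choose bases of eigenvectors of $E_x$ and $E_{x'}$, with the weights in the same order. They are points $v,v'$ of the fixed locus $V^D$, and they lift $\gamma$ and $\gamma'$ to graded points of $[V/T]$. The two lifts have the same evaluation, since they agree on $\CHb(\cZ^\circ)$ and on the characters of $T$.

Let $F$ be the connected component of $V^D$ that contains $v$. It is closed, $T$-stable and smooth, with tangent space $(T_vV)^D$ at $v$ (\cite[Prop.~A.8.10]{CGP}). So the class of $[F/T]$ has a nonzero value at the first lift, hence at the second. This forces $v'\in F$. The connected family $F\times BD\to\cX$ shows that $\gamma$ and $\gamma'$ are equivalent.
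\end{proof}

We prove the remaining parts in a form that will also apply to tautological rings. Let $\Bbbk$ be $\bZ$ or $\bQ$. We say that a set of homogeneous elements of positive degree in $\CHb(\cX)_\Bbbk$ is \emph{detecting} if, at every nontrivial $K$-graded point, one of them has a nonzero value. Here $K$ is arbitrary if $\Bbbk=\bZ$, and has characteristic $0$ if $\Bbbk=\bQ$.

The set of all homogeneous elements of positive degree is detecting. Indeed, if they all vanish at $(\Lambda,x,\rho)$, then this graded point has the same evaluation as the trivial one at $x$, and part (i) gives $\Lambda=0$.

\begin{proposition}\label{prop.finite}
Every detecting set contains a finite detecting set $\{a_1,\dots,a_r\}$. Put $R=\Bbbk[a_1,\dots,a_r]$.
\begin{enumerate}[(i)]
\item For every representable morphism $BD\to\cX$, the ring $(\Sym\widehat D)_\Bbbk$ is finite over $R$.
\item For every representable morphism of stacks $\cY\to\cX$, the $R$-module $\CH_\bullet(\cY)_\Bbbk$ is generated in finitely many degrees.
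\item If moreover $\cY$ is smooth, then the quotient of $\CHb(\cY)_\Bbbk$ by some nilpotent ideal is finite over $R$. In particular, $\CHb(\cY)_\Bbbk$ is integral over $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use coefficients in $\Bbbk$ throughout. Let $\Sigma$ be a detecting set, let $f\colon BD\to\cX$ be representable, and put $P=\Sym\widehat D$. If a homomorphism $\xi\colon P\to K$ kills $f^*\Sigma$, then $(f,\xi)$ is trivial, so $\xi$ kills $\widehat D$. Thus $\widehat D$ lies in every prime ideal that contains $\Sigma P$, and $P/\Sigma P$ is bounded.

Apply this to models of $\cX$. The rings $P_i$ are noetherian and finite in number, so some finite subset of $\Sigma$ generates all the ideals $\Sigma P_i$. This subset is detecting, because every graded point is equivalent to some $(f_i,\xi)$.

Now apply the first paragraph to this finite subset. The graded Nakayama lemma gives (i). Lemma~\ref{lem.models}(ii) shows that the quotient of $\CH_\bullet(\cY)$ by $(a_1,\dots,a_r)$ is bounded, and (ii) follows by descending induction on the dimension of cycles. For (iii), choose models of $\cY$. The kernel of $\CHb(\cY)\to\prod_iP_i$ is nilpotent by Lemma~\ref{lem.models}(iii). The image is finite over $R$, by (i) and because $R$ is noetherian.
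\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}(ii) and (iii)]
Part (ii) is Proposition~\ref{prop.finite}(ii) for $\cY=\cX$. Every morphism $BD\to\cX$ factors through a model, so $\PP(\cX)$ is a subring of $\prod_iP_i$. It is therefore finite over $R$, and the kernel of $A\to\PP(\cX)$ is nilpotent by Lemma~\ref{lem.models}(iii).

Since $\prod_iP_i$ is finite over $\PP(\cX)$, every homomorphism $\PP(\cX)\to K$ extends to some $P_i$. Hence the first of the maps
\[
\Gamma_K(\cX)\longrightarrow\Hom(\PP(\cX),K)\longrightarrow\Hom(A,K)
\]
is surjective. The composite is bijective, so both maps are bijective. A finite morphism of schemes that is bijective on geometric points is a universal homeomorphism.
\end{proof}

\begin{corollary}\label{cor.dim}
Let $\cX$ be a nonempty smooth stack.
\begin{enumerate}[(i)]
\item The Krull dimension of $\CHb(\cX)_\bQ$ is the largest $r$ such that some stabilizer contains $\bG_m^r$. For a prime $p$, that of $\CHb(\cX)/p$ is the largest $r$ such that some stabilizer contains $\mu_p^r$.
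\item For every graded point $\gamma$, the component $\cW_\gamma$ is of finite type.
\end{enumerate}
\end{corollary}

\begin{proof}
For representable $BD\to\cX$, the morphism $\Spec\Sym\widehat D\to\Spec A$ is finite. The finitely many morphisms of this kind that come from models are jointly surjective. Taking the fibers over $\bQ$ and $\bF_p$ gives (i).

Every $k$-point of $\cW_\gamma$ lies in a family $S_i\to\cW_\gamma$ defined by a homomorphism $D_\Lambda\to D_i$. This homomorphism is determined by an extension of $\ev_\gamma$ to $P_i$, and there are only finitely many extensions. Hence a quasi-compact open substack of $\cW_\gamma$ contains all its $k$-points, which proves (ii).
\end{proof}

\subsection{The local rings}
Fix a $K$-graded point $\gamma$ of a smooth stack $\cX$, and write $D=D_\Lambda$ and $\cW=\cW_\gamma$. The automorphism group of an object $(x,\rho)$ of $\cW$ is the centralizer of $\rho$, which contains the image of $\rho$. This defines a morphism $\sigma\colon\cW\to\cW^D$. Its values are equivalent graded points of $\cW$, whose class we denote by $\gamma_\cW$.

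The following theorem is an integral analogue of nonabelian localization in the $K$-theory of quotient stacks (\cite{EGnonab}).

\begin{theorem}\label{thm.local}
Suppose that $k$ has characteristic $0$ and that $\cW\to\cX$ is quasi-projective. Then the homomorphism
\[
\CHb(\cX)\longrightarrow\CHb(\cW)
\]
induces an isomorphism between the strict henselizations at $\ev_\gamma$ and at $\ev_{\gamma_\cW}$. The quasi-projectivity hypothesis holds for all $\gamma$ if the inertia stack of $\cX$ is quasi-affine over $\cX$.
\end{theorem}

\begin{proof}
We begin with the last assertion. In characteristic $0$, finitely many elements of $D(k)$ generate a dense subgroup of $D$, and this subgroup stays schematically dense after any base change. Evaluating $\rho$ at these elements defines a monomorphism from $\cW$ to a fiber power of the inertia stack over $\cX$. It is of finite type by Corollary~\ref{cor.dim}, hence quasi-affine by Zariski's main theorem. So $\cW\to\cX$ is quasi-affine and of finite type, and thus quasi-projective.

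\smallskip
\emph{Step 1: a compactification.} Take a projective closure of $\cW$ over $\cX$, and apply a resolution of singularities that is functorial for smooth morphisms (\cite[Thm.~3.36]{Kollar}). We obtain a projective morphism $q\colon\Wb\to\cX$, where $\Wb$ is smooth and contains $\cW$ as a dense open substack.

We claim that $\sigma$ identifies $\cW$ with a connected component of $\Wb^D$. The morphism $\Wb^D\to\cX^D$ is representable and separated, because it factors through a monomorphism to $\Wb\times_\cX\cX^D$. Now $\sigma$ is a section of it over the component $\cW$, so $\sigma$ is a closed immersion. Let $\Omega\subset\Wb^D$ be the component that contains its image. The open substack $\Omega\cap\cW^D$ is dense and connected. Its objects are triples $(x,\rho,\rho')$ with $\rho$ and $\rho'$ commuting, and it maps to $\cX^D$ by $(x,\rho,\rho')\mapsto(x,\rho'\rho^{-1})$. By Proposition~\ref{prop.hom}(ii), we have $\rho'=\rho$ at all its $k$-points. So $\sigma$ has dense image in the reduced stack $\Omega$, which proves the claim.

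Put $\phi=\ev_\gamma$, and let $\psi\colon\CHb(\Wb)\to K$ be the evaluation at $\gamma_\cW$. By Theorem~\ref{thm.main}(i), the graded points of $\Wb$ with evaluation $\psi$ are the $k$-points of $\Omega$. We have therefore shown:
\begin{itemize}
\item[$(*)$] A graded point of $\cX$ with evaluation $\phi$ has, up to unique isomorphism, exactly one lift to $\Wb$ with evaluation $\psi$. This lift lies in $\cW$.
\end{itemize}

\smallskip
\emph{Step 2: idempotents.} Let $\widetilde A$ be the strict henselization of $A=\CHb(\cX)$ at $\phi$. For a stack $\cY$ over $\cX$, put $M(\cY)=\CH_\bullet(\cY)\otimes_A\widetilde A$. The excision sequence, the pushforwards and the Gysin maps all extend to these modules.

Suppose that $\cY$ is smooth and representable over $\cX$. By Proposition~\ref{prop.finite}(iii), the ring $M(\cY)$ is a nilpotent extension of a finite $\widetilde A$-algebra. It is thus a finite product of strictly henselian local rings, one for each homomorphism $\chi\colon\CHb(\cY)\to K$ that extends $\phi$. Let $\epsilon_\chi$ be the corresponding idempotent. The factor $\epsilon_\chi M(\cY)$ is ind-\'etale over $\CHb(\cY)$, so it is the strict henselization at $\chi$.

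Let $(\cY_1,\chi_1)$ and $(\cY_2,\chi_2)$ be two such pairs, and let $\cY$ be a locally closed substack of $\cY_1\times_\cX\cY_2$. Then:
\begin{itemize}
\item[$(**)$] If no graded point of $\cY$ has evaluations $\chi_1$ and $\chi_2$ on the two factors, then $\epsilon_{\chi_1}\epsilon_{\chi_2}M(\cY)=0$.
\end{itemize}
To see this, apply Lemma~\ref{lem.models}(i) to $\cY\to\cY_1\times\cY_2$, with
\[
R=\CHb(\cY_1)\otimes\CHb(\cY_2),\qquad
C=\epsilon_{\chi_1}M(\cY_1)\otimes_{\widetilde A}\epsilon_{\chi_2}M(\cY_2).
\]
If the conclusion of $(**)$ fails, then $\epsilon_{\chi_1}\epsilon_{\chi_2}\ne0$ in $M(BD_i)$ for some model of $\cY$. This idempotent then has value $1$ at some extension $\xi\colon P_i\to K$ of $\phi$, and $(f_i,\xi)$ has evaluations $\chi_1$ and $\chi_2$.

Write $\epsilon=\epsilon_\psi$. Apply $(**)$ with $\cY_1=\cX$, $\cY_2=\Wb$ and $\cY=\Wb\setminus\cW$. By $(*)$ and excision, we get $\epsilon M(\Wb)=\epsilon M(\cW)$, and this ring is the strict henselization of $\CHb(\cW)$ at $\ev_{\gamma_\cW}$. It remains to prove that
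\[
\alpha\colon\widetilde A\longrightarrow\epsilon M(\Wb),\qquad a\longmapsto\epsilon\,q^*a,
\]
is bijective. Put $t=q_*\epsilon\in\widetilde A$. The projection formula gives $q_*\alpha(a)=ta$.

\smallskip
\emph{Step 3: the other composite.} Let $p_1,p_2$ be the projections of $\Wb\times_\cX\Wb$, let $\Delta$ be its diagonal, and let $v=q^![\Wb]$ be the refined Gysin class on it. For $b\in M(\Wb)$ we have
\[
q^*q_*b=p_{1*}(p_2^*b\cap v).
\]
By $(*)$, a graded point of the fiber product with both evaluations equal to $\psi$ lies on the diagonal. By $(**)$ and excision, $p_1^*\epsilon\cdot p_2^*\epsilon\cap v=\Delta_*u$ for some $u\in M(\Wb)$. Hence $\alpha(q_*b)=ub$ for all $b\in\epsilon M(\Wb)$. The case $b=\epsilon$ gives $u\epsilon=\alpha(t)$, so
\[
\alpha(q_*b)=\alpha(t)\,b .
\]
It now suffices to show that $t$ is a unit, that is, $\phi(t)\neq0$.

\smallskip
\emph{Step 4: the value of $t$.} The image of $q$ is $\cZ=\cZ_\gamma$. By generic smoothness, $\Wb\to\cZ$ is smooth over a nonempty smooth open substack $\cZ^\circ$. Choose a $k$-point of $\cW$ over $\cZ^\circ$, and regard it as a morphism $w\colon BD\to\cZ^\circ$. Put $\cF=BD\times_\cX\Wb$. The projection $g\colon\cF\to BD$ is smooth and projective, and $\sigma(w)$ gives a section $s$ of it.

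Let $\xi\colon\Sym\Lambda\to K$ be the map induced by the inclusion of $\Lambda$. The only graded point of $BD$ with evaluation $\xi$ is the identity. By $(*)$, the only graded point of $\cF$ with evaluations $\xi$ and $\psi$ is $s$. So $(**)$ gives $\epsilon_\xi\epsilon=s_*c$ in $M(\cF)$, for some $c\in M(BD)$. Applying $s^*$ and then $\xi$, we find $1=\xi(c)\,\xi(\ctop(N_s))$, so $\xi(c)\ne0$.

For $b\in M(\Wb)$, the self-intersection formula on $\cZ^\circ$ and base change give $w^*q_*b=w^*[\cZ]\cdot g_*(b|_\cF)$. Since $\xi(\epsilon_\xi)=1$, we obtain
\[
\phi(t)=\phi([\cZ])\,\xi\bigl(g_*(\epsilon_\xi\epsilon)\bigr)=\phi([\cZ])\,\xi(c).
\]
This is nonzero by Lemma~\ref{lem.key}.
\end{proof}

\begin{example}
Let $\gamma$ be a word of length one for $\cT^{\le2}$, with $K$ of characteristic $0$. A second node of weight zero can appear on either side of the given node, and $\cW\cong B\bG_m\times[(\bA^2\setminus0)/\bG_m^2]$. Its Chow ring is $\bZ[x,a,b]/(ab)$. This agrees with the description of $\Spec\QSym_2$ as a plane whose two coordinate axes have been glued together.
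\end{example}

\subsection{Singular cohomology}

\begin{theorem}\label{thm.cohomology}
If $\cX$ is a smooth stack over $\bC$, then $H^\bullet(\cX,\bZ)$ is a finitely generated ring.
\end{theorem}

\begin{proof}
We may assume that $\cX$ is connected. Recall that $H^\bullet(BD,\bZ)$ contains $\Sym\widehat D$ and is finite over it (\cite{Venkov,Quillen}). Moreover, every homomorphism $\Sym\widehat D\to K$ extends uniquely to $H^{\mathrm{even}}(BD,\bZ)$. In characteristic $0$, uniqueness holds because the two rings agree rationally. In characteristic $p$, it holds because $H^\bullet(BD,\bZ)/p$ embeds in $H^\bullet(BD,\bF_p)$, where the $p$-th power of any even class comes from $\Sym\widehat D$. Hence even cohomology classes of $\cX$ have values at graded points, and these depend only on the equivalence class.

We claim that at a nontrivial graded point $\gamma$, some class of positive even degree has a nonzero value. If $\cZ_\gamma\neq\cX$, then by Lemma~\ref{lem.key} we can take the fundamental class of $\cZ_\gamma$. Otherwise we may assume that $\gamma$ lies in an open substack $[V/\GL_n]$. The weights of $\gamma$ on the bundle $E$ generate $\Lambda\ne0$, so some $c_j(E)$ with $j>0$ has a nonzero value. The bundle $E$ extends to a projective modification of $\cX$ that is an isomorphism over $[V/\GL_n]$ (\cite[\S2]{Kresch}), and we may take this modification to be smooth. The pushforward of the $j$-th Chern class is an extension of $c_j(E)$ to $\cX$. This proves the claim.

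Choose models of $\cX$. By the claim, $\widehat{D_i}$ lies in the radical of the ideal of $H^{\mathrm{even}}(BD_i,\bZ)$ generated by the classes of positive even degree on $\cX$. As in Proposition~\ref{prop.finite}, there is a finitely generated graded subring $R\subset H^{\mathrm{even}}(\cX,\bZ)$ over which all $H^\bullet(BD_i,\bZ)$ are finite.

Each $S_i$ has the homotopy type of a finite complex. The Leray spectral sequence of $S_i\times BD_i\to S_i$ is $R$-linear, so the cohomology of each model is finite over $R$. The Gysin sequences give the same for the stacks $[V/T]$. The cohomology of $[V/\GL_n]$ is a submodule of that of $[V/T]$. The Gysin sequences of the stratification of $\cX$ now show that $H^\bullet(\cX,\bZ)$ is finite over $R$.
\end{proof}

\begin{remark}\label{rem.diagonal}
With rational coefficients and quasi-affine diagonal, Theorem~\ref{thm.cohomology} is due to Nath. His examples show that neither smoothness nor affineness of the stabilizers can be omitted (\cite{Nath}).

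The diagonal of $\cT^{\le2}$ is not quasi-affine. Consider the atlas $\bA^2\to\cT^{\le2}$ and the smooth space $\bA^2\times_\cT\bA^2$. Over $(\bA^2\setminus0)^2$, it is the complement of a subset of codimension $2$ in the normal affine variety $x_1x_2=uy_1y_2$, where $u$ is invertible. Its global functions are therefore polynomials in the $x_i$, the $y_i$ and $u^{\pm1}$. They cannot separate the points of the fiber $\bG_m^2$ over the origin.
\end{remark}

\section{\texorpdfstring{Application to $\fM_{g,n}$}{Application to prestable curves}}\label{sn.curves}

Let $(g,n)\ne(1,0)$. Every open substack $\cU\subset\fM_{g,n}$ of finite type is a smooth stack in our sense. For a dual graph $\Gamma$, the gluing morphism
\[
\xi_\Gamma\colon\prod_v\fM_{g(v),n(v)}\longrightarrow\fM_{g,n}
\]
is representable and finite. The tautological ring $R^\bullet(\cU)\subset\CHb(\cU)_\bQ$ is spanned by the restrictions of the classes $\xi_{\Gamma*}\alpha$, where $\alpha$ is a monomial in the $\psi$ and $\kappa$ classes of the factors. It is a subring (\cite{BS1}), and in genus $0$ it is the whole rational Chow ring (\cite[Thm.~1.2]{BS2}). The following result therefore answers \cite[Question 1]{BS2}.

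\begin{theorem}\label{thm.taut}
For every open substack $\cU\subset\fM_{g,n}$ of finite type, $R^\bullet(\cU)$ is a finitely generated $\bQ$-algebra. In particular, its Hilbert series is rational.
\end{theorem}

\begin{proof}
We first show that the homogeneous tautological classes of positive degree form a detecting set. This is clear for $g=0$, so let $g\geq1$. Let $\gamma$ be a nontrivial $K$-graded point, with $K$ of characteristic $0$. A $k$-point of $\cW_\gamma$ is a curve with a faithful action of a torus. The torus preserves the components of the normalization and fixes their special points, so it acts trivially on the stable components. The other components have no moduli. By varying the stable components, we see that the image of $\cW_\gamma$ contains all curves in $\cU$ with the same dual graph.

Since $\cZ_\gamma$ is irreducible, it is the closure in $\cU$ of a single stratum, and $[\cZ_\gamma]$ is tautological. This class has positive degree, because smooth curves of type $(g,n)$ have finite automorphism groups. It is nonzero at $\gamma$ by Lemma~\ref{lem.key}.

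We can thus choose the ring $R$ of Proposition~\ref{prop.finite} inside $R^\bullet(\cU)$. Only finitely many of the stacks $\cU_\Gamma=\xi_\Gamma^{-1}(\cU)$ are nonempty. Fix one of them and a vertex $v$, and let $\pi\colon\cC_v\to\cU_\Gamma$ be the universal curve of this vertex. The $\kappa$ classes at $v$ are $\pi_*(c^{j+1})$, where $c$ is the first Chern class of the log canonical bundle and $\pi_*$ is the proper pushforward of \cite[App.~B]{BS1}. The stack $\cC_v$ is smooth and representable over $\cU$, so $c$ is integral over $R$ by Proposition~\ref{prop.finite}(iii). By the projection formula, the $\kappa$ classes at $v$ span a finite $R$-module.

The $R$-subalgebra of $\CHb(\cU_\Gamma)_\bQ$ generated by all $\psi$ and $\kappa$ classes is therefore finitely generated. It is also integral over $R$, hence finite. Its pushforwards, for the finitely many $\Gamma$, span a finite $R$-module that contains $R^\bullet(\cU)$. So $R^\bullet(\cU)$ is finite over $R$.
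\end{proof}

In genus $0$ we can use integer coefficients.

\begin{theorem}
Let $k$ have characteristic $0$. For every $n\geq0$ and every open substack $\cU\subset\fM_{0,n}$ of finite type, the ring $\CHb(\cU)$ is finitely generated.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm.main}(ii) and excision, it is enough to show that each Chow group of each stratum $\cS$ of $\fM_{0,n}$ is finitely generated. Fix an integer $N$. Call a morphism an \emph{approximation} if it is a composite of affine bundles and of open immersions whose complements have codimension greater than $N$. It induces isomorphisms on $\CH^d$ for $d\le N$. Call an algebraic space \emph{elementary} if it has a finite stratification by open subsets of affine spaces. Its Chow groups are then finitely generated.

Suppose that $n\geq1$. We show by induction on the number of nodes that $\cS$ has an approximation by an elementary space. Identify the component that carries the first marking with $(\bP^1,\infty)$, whose automorphism group is $\Aff=\bG_a\rtimes\bG_m$. At each of its other special points there is a marking or an attached branch. Sort these by combinatorial type, and suppose that type $j$ occurs $m_j$ times. The branches of type $j$ are parametrized by a stratum $\cS_j$ with fewer nodes and at least one marking. For a marking, we let $\cS_j$ be a point. Then $\cS$ is the quotient by $\Aff$ of the stack of configurations of distinct points in $\bA^1$ in which, for each $j$, there are $m_j$ unordered points labeled by objects of $\cS_j$.

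Choose approximations $Y_j\to\cS_j$ by elementary spaces, and let $Y$ be the space of such configurations with labels in the $Y_j$. Then $[Y/\Aff]\to\cS$ is an approximation. Stratify $Y$ according to how many labels lie in each stratum of each $Y_j$. A piece of this stratification is stable under $\Aff$. It parametrizes configurations in which, for each index $\beta$, there are $m_\beta$ points labeled in an open subset of $\bA^{e_\beta}$. These $m_\beta$ points are the roots of a monic polynomial, and their labels are the values of $e_\beta$ unique polynomials of degree less than $m_\beta$. So each piece is open in an affine space. Finally,
\[
\bigl(Y\times(\bA^{N+1}\setminus0)\bigr)/\bG_m\longrightarrow[Y/\bG_m]\longrightarrow[Y/\Aff]
\]
is an approximation. Its source is elementary, because over each affine cell of $\bP^N$ it is the product of that cell with $Y$.

Now let $n=0$. The dual tree has a central edge or a central vertex, which is preserved by all automorphisms. In the first case, $\cS$ is approximated by a product of two elementary spaces, or by $[Y^2/(\bZ/2)]$ with $Y$ elementary. The latter stack is stratified by open subsets of affine spaces and open substacks of vector bundles over $B\mu_2$, so its Chow groups are finitely generated.

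In the second case, we repeat the construction with $\bP^1$ and $\PGL_2$ in place of $\bA^1$ and $\Aff$. The pieces of $[Y/\PGL_2]$ are open in vector bundles over open substacks of stacks of the form
\[
\Bigl[\,\prod\nolimits_\beta\bP(\Sym^{m_\beta}k^2)\big/\PGL_2\Bigr].
\]
If all $m_\beta$ are even, this is an iterated projective bundle over $B\PGL_2$, whose Chow ring is $\bZ[c_2,c_3]/(2c_3)$ (\cite{Pandharipande,MV}). If some $m=m_\beta$ is odd, it is an iterated projective bundle over the complement of the zero section of the vector bundle $\Sym^m\otimes\det^{(1-m)/2}$ on $B\GL_2$. In both cases the Chow groups are finitely generated.
\end{proof}

Without the finite type hypothesis the Hilbert series need not be rational, so the answer to \cite[Question 2]{BS2} is negative.

\begin{proposition}
Let $\cU\subset\fM_{0,3}$ be the union of the strata in which one component carries all three markings and meets every other component. Then $\cU$ is open, and
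\[
\sum_{d\ge0}\dim\CH^d(\cU)_\bQ\;t^d=\prod_{i\geq1}\frac1{1-t^i}.
\]
This series is not rational.
\end{proposition}

\begin{proof}
The dual graphs that occur are stars, and contracting an edge of a star gives a star. Hence $\cU$ is open. The stratum with $m$ nodes is
\[
\bigl[\bigl(M_{0,3+m}\times(B\Aff)^m\bigr)/S_m\bigr].
\]
Since $M_{0,3+m}$ is open in $\bA^m$, the rational Chow ring of this stratum is $\bQ[x_1,\dots,x_m]^{S_m}$, where $x_i$ is the class of the tangent line to the $i$-th tail at its node. The top Chern class of the normal bundle is $x_1\cdots x_m$, which is not a zero divisor. As in \cite{Oesinghaus}, the excision sequences are therefore short exact, and the Hilbert series is
\[
\sum_{m\geq0}\frac{t^m}{(1-t)\cdots(1-t^m)}=\prod_{i\geq1}\frac1{1-t^i}.
\]
This series converges for $|t|<1$, and it grows faster than every power of $(1-t)^{-1}$ as $t$ increases to $1$. So it is not rational.
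\end{proof}

\end{document}
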